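\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Wulff Shapes in Random Media and Flows]{Wulff Shapes for Reaction-Diffusion Equations in Random Media and Flows in All Dimensions}
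\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a shape theorem for reaction-advection-diffusion equations with stationary ergodic ignition or monostable reactions and stationary ergodic mean-zero incompressible flows, in every dimension. Under a weak monotonicity condition on the reaction, spreading solutions almost surely converge in $L^1$, after ballistic rescaling, to the characteristic function of a deterministic convex set. We also construct stationary random fronts in the normal directions of this set, and prove homogenization for convex initial sets when it has no corners. These results cannot be improved in two natural ways. For each $d\ge4$ we construct an isotropic mixing ignition reaction whose transition zones almost surely grow linearly, so that the convergence is not uniform. This disproves a conjecture of Lin and Zlato\v s. In the same medium all convex initial sets homogenize, but a union of two balls violates the effective Hamilton-Jacobi equation.
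\end{abstract}

\subjclass[2020]{35K57, 35B27, 35B40, 60H25}
\keywords{stochastic homogenization, ignition reactions, random flows, Wulff shape, random fronts}

\maketitle

\section{Introduction and Main Results}

\subsection{Background and informal discussion}
We study solutions $0\le u\le 1$ to
\begin{equation}\label{eq:main}
u_t+b(x,\om)\cdot\nabla u=\Delta u+f(x,u,\om)\qquad\text{on }(0,\infty)\times\RR^d,
\end{equation}
where $d\ge2$, and the incompressible flow $b$ and the reaction $f\ge0$ are stationary ergodic random fields. One may think of $u$ as the temperature of a burning medium. The basic question is whether a fire started in a bounded region looks like $t\cS$ at large times $t$, for a deterministic set $\cS$ called the \emph{Wulff shape}. More generally, one asks whether the rescaled solutions
\begin{equation}\label{eq:scale}
u^\ve(t,x):=u\left(\frac t\ve,\frac x\ve\right)
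\end{equation}
converge as $\ve\to0$ to characteristic functions of sets that move by an equation
\begin{equation}\label{eq:HJ}
\bar u_t=c^*\left(-\frac{\nabla\bar u}{|\nabla\bar u|}\right)|\nabla\bar u|.
\end{equation}

In periodic media the Wulff shape exists and is determined by the speeds of pulsating fronts \cite{Xin,BH,Wei,Ros}. In random media much is known for KPP reactions, whose dynamics is governed by the linearization at $u=0$; see Lions and Souganidis \cite{LS}, Nolen and Xin \cite{NX}, and Zhang and Zlato\v s \cite{ZZkpp}. The reactions of combustion theory vanish below an ignition temperature, so linearization says nothing about them. For these \emph{ignition reactions}, deterministic speeds and random fronts were obtained on the line and in cylinders by Nolen and Ryzhik \cite{NR} and Zlato\v s \cite{Zla1}.

The first results on $\RR^d$ are due to Lin and Zlato\v s \cite{LZ}. For $b=0$ and $d\le3$ they proved that a Wulff shape exists, and that ignition reactions homogenize if this shape has no corners, as happens in isotropic media. Zhang and Zlato\v s \cite{ZZ1,ZZ2} then treated media with a finite range of dependence, again unconditionally only for $b=0$ and $d\le3$. These works rest on a theorem of Zlato\v s \cite{Zla2}, which says that for $d\le3$ the set $\{u\ge\eta\}$ stays within a bounded distance of $\{u\ge1-\eta\}$. He also showed that for $d\ge4$ a small value of $u$ may run ahead along a line. Conjecture~1.12 of \cite{LZ} asserts that in stationary ergodic media the distance between the two sets is nevertheless $o(t)$ almost surely. By \cite[Theorem 1.11]{LZ}, this would yield a Wulff shape in all dimensions.

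We show that the conjecture is false for every $d\ge4$, but that a Wulff shape does exist in every dimension if convergence is understood in $L^1$. Our proof needs no bound on the width of the transition zone, and it allows arbitrary bounded Lipschitz mean-zero incompressible flows. To our knowledge it gives the first shape theorem for ignition reactions in stationary ergodic flows on $\RR^d$, even for $d=2,3$ and $f=f(u)$. In the language of combustion, the turbulent flame speed in such flows is well defined.

The main difficulty is the following. Subadditivity identifies a convex set $\cS$ that describes the burned region $\{u\approx1\}$. It does not exclude that a macroscopic region outside of $t\cS$ is warmed up without being ignited. We exclude this by a heat budget. We construct an entire solution $U$ whose burned region advances like a tangent half-space of $t\cS$, and which is statistically stationary when viewed from its own interface. Since $0\le U\le1$, the expected heat that $U$ releases at a point over all time is finite. Hence it releases almost none at macroscopic distances from the interface. This does not show that $U$ is small there. However, any solution $u\le U$ satisfies
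\[
(\partial_t+b\cdot\nabla-\Delta)\big[u^2\psi(U)^2\big]\le C\big(f(x,U)+|\nabla U|^2\big)
\]
with a suitable cutoff $\psi$. So if $u$ starts from $0$ ahead of the interface, it remains small there on average.

\subsection{Relation to earlier methods}
The use of travel times between hot balls, and the idea of reading front speeds off tangent hyperplanes of $\cS$, come from \cite{LZ}. Our construction of $U$ is modeled on the averaged Busemann functions of Hoffman \cite{Hof} and Damron and Hanson \cite{DH} in first passage percolation, and on the correctors of Cardaliaguet and Souganidis \cite{CS2}.

When $b\ne0$ we must first show that the flow does not extinguish large flames. For this we bound the area of level sets by the reaction and the dissipation, in the spirit of Constantin, Kiselev, Oberman, and Ryzhik \cite{CKOR}, and then use isoperimetry. Isoperimetry and incompressibility were combined earlier for the G-equation, a first order model of flames in flows \cite{CS1,BIN}.

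Our counterexample combines the mechanism of \cite{Zla2} with rare long segments at infinitely many scales, a device introduced for Hamilton-Jacobi equations by Ziliotto \cite{Zil} (see also \cite{FS}). We arrange the segments in pairs, which ignite the surrounding medium only when both are burning. This lets two distant fires interact.

\subsection{Hypotheses and main results}
Fix $M\ge1$, $\theta_0\in(0,1)$, and a Lipschitz function $f_0$ on $[0,1]$ that vanishes on $[0,\theta_0]\cup\{1\}$ and is positive on $(\theta_0,1)$. Let $\theta_1:=\frac{1+\theta_0}2$ and $\theta_2:=\frac{1+\theta_1}2$. We consider pairs $\om=(b,f)$ with the following properties.

\smallskip
\noindent(H1) \emph{Uniform bounds:} $b:\RR^d\to\RR^d$ and $f:\RR^d\times[0,1]\to[0,\infty)$ are $M$-Lipschitz, and
\[
|b|\le M,\qquad \nabla\cdot b=0,\qquad f(x,0)=f(x,1)=0,\qquad f(x,u)\ge f_0(u).
\]

Let $\Om$ be the set of all such pairs. It is a compact metrizable space under locally uniform convergence, and $\RR^d$ acts on it by $\sT_y(b,f):=(b(\cdot+y),f(\cdot+y,\cdot))$. We identify a random medium with its law $\PP$, a completed Borel probability measure on $\Om$, and usually drop $\om$ from the notation.

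\smallskip
\noindent(H2) \emph{Stationarity and ergodicity:} $\PP$ is invariant and ergodic under $\{\sT_y\}$, and $\EE[b(0)]=0$.

\smallskip
\noindent(H3) \emph{Weak monotonicity:} there is $K\ge1$ such that almost surely
\[
f(x,u)\le Kf(x,u')\qquad\text{whenever }x\in\RR^d\text{ and }0\le u\le u'\le\theta_1.
\]

Hypothesis (H3) holds, for instance, if $f$ is comparable on $\RR^d\times[0,\theta_1]$ to a function that is non-decreasing in $u$. This covers the usual ignition reactions (also with random ignition temperatures), as well as Arrhenius, Zeldovich, and logistic ones. Some such condition is needed, because (H1) permits homogeneous reactions with intermediate zeros, whose solutions form plateaus of linearly growing width \cite{Zla2,ZZ1}.

All solutions below take values in $[0,1]$. We say that $u$ \emph{invades} if $u(t,\cdot)\to1$ locally uniformly as $t\to\infty$, and we write $B_r:=B_r(0)$.

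\begin{thm}\label{T.shape}
Assume (H1)--(H3). There is a bounded open convex set $\cS\ni0$ such that the following hold for almost all $\om$.

(i) For each $\theta>\theta_0$ there is $R<\infty$ such that every solution with $u(0,\cdot)\ge\theta\chi_{B_R}$ invades.

(ii) If $u$ invades, and $u(0,\cdot)$ has compact support and supremum less than $1$, then
\[
\lim_{t\to\infty}\int_{\RR^d}|u(t,tx)-\chi_{\cS}(x)|\,dx=0,
\]
and $u(t,tx)\to1$ uniformly for $x$ in compact subsets of $\cS$.
\end{thm}

Let $c^*(e):=\sup_{y\in\cS}y\cdot e$ for $e\in\Sph$. Let $\cN$ be the set of outer unit normals to $\cS$ at those boundary points where the supporting hyperplane is unique. Following \cite{LZ}, we say that $\cS$ has \emph{no corners} if $\cN=\Sph$. We call the medium \emph{isotropic} if its law is invariant under rotations. From now on $u^\ve$ denotes the rescaling \eqref{eq:scale} of a solution to \eqref{eq:main}, which may itself depend on $\ve$.

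\begin{thm}\label{T.hom}
Assume (H1)--(H3). The following holds for almost all $\om$. Let $A\subseteq\RR^d$ be open and non-empty, let $\alpha>0$, and let
\[
(\theta_0+\alpha)\chi_A\le u^\ve(0,\cdot)\le(1-\alpha)\chi_A .
\]
Then $u^\ve(t,\cdot)\to\chi_{A+t\cS}$ in $L^1_{\rm loc}(\RR^d)$ as $\ve\to0$, for every $t>0$, in each of these cases:

(i) $A$ is a half-space with outer normal $e\in\cN$;

(ii) $A$ is convex and $\cS$ has no corners.

\noindent If the medium is isotropic, then $\cS$ is a ball and (ii) applies.
\end{thm}

{\it Remark.} Part (i) says that $c^*(e)$ is a deterministic front speed in the $L^1_{\rm loc}$ sense. By the Hopf-Lax formula, $\chi_{A+t\cS}$ is the solution of \eqref{eq:HJ} with initial datum $\chi_A$, for any open $A$; see the proof of \cite[Theorem 1.4(iv)]{LZ}.
\smallskip

To state the counterexample we recall some notions from \cite{LZ}. The \emph{width} $L_{u,\eta}(t)$ is the infimum of all $L$ such that each point of $\{u(t,\cdot)\ge\eta\}$ lies within distance $L$ of a point whose distance from $\{u(t,\cdot)<1-\eta\}$ exceeds $1/\eta$. An \emph{ignition reaction} vanishes for $u$ near $0$ and is non-increasing in $u$ near $1$, uniformly in $(x,\om)$. Let $c_0$ be the traveling front speed for $f_0$. We write $f\in\cF$ if there are $\zeta\in(0,c_0^2/4)$ and $\zeta'>0$ such that almost surely
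\[
f(x,u)\ge\zeta'\qquad\text{whenever}\qquad\inf\{s\mid f(x,s)>\zeta s\}\le u\le\theta_0 .
\]
Suppose that $b=0$, $f\in\cF$, and $u(0,\cdot)=\theta_1\chi_{B_R}$ with $R$ large. If $d\le3$, then
\begin{equation}\label{eq:BW}
\limsup_{t\to\infty}L_{u,\eta}(t)<\infty\qquad\text{for each }\eta\in(0,\tfrac12)
\end{equation}
by \cite{Zla2} (see Theorem 2.3 and the beginning of Section 3 in \cite{LZ}). Conjecture 1.12 in \cite{LZ} states that $L_{u,\eta}(t)=o(t)$ almost surely, for every $d$.

\begin{thm}\label{T.counter}
For each $d\ge4$ there is an isotropic and mixing medium satisfying (H1)--(H3), with $b=0$, $\theta_0=\frac12$, and an ignition reaction $f\in\cF$, for which the following hold almost surely. The constants $\eta_*,W,t_*>0$ are deterministic.

(i) Every invading solution with compactly supported initial datum satisfies
\[
\liminf_{t\to\infty}\frac{L_{u,\eta}(t)}t\ge2W\qquad\text{for all }\eta\in(0,\eta_*].
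\]
There is no Wulff shape, and no front speed in any direction, in the uniform sense of \cite[Definitions 1.2 and 1.3]{LZ}.

(ii) Let $A:=B_1(2e_1)\cup B_1(-2e_1)$ and $u^\ve(0,\cdot)=\frac34\chi_A$. Then $u^\ve(t_*,\cdot)\to1$ uniformly on a neighborhood of the origin that is disjoint from $A+t_*\cS$.
\end{thm}

{\it Remarks.} 1. In this medium every convex set expands with the same constant normal speed, by Theorem \ref{T.hom}. This leaves one candidate for the effective equation \eqref{eq:HJ}, and (ii) rules it out. Hence $L^1$ convergence in Theorem \ref{T.shape} cannot be replaced by uniform convergence away from $\partial\cS$, and convexity of $A$ cannot be dropped from Theorem \ref{T.hom}(ii). It also follows that the restriction $d\le3$ in Theorem 1.4(i) and Corollary 1.10 of \cite{LZ} is sharp.

2. The medium has an infinite range of dependence. We make no claim about uniform convergence under stronger mixing hypotheses, or for $d\le3$ and $b\ne0$.
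\smallskip

Our last result provides the solutions $U$ mentioned above. It also addresses the question, raised in the introduction of \cite{LZ}, of whether pulsating fronts have an analog in stationary ergodic media. Consider triples $(\om,U,\sigma)$, where $U:\RR\times\RR^d\to[0,1]$ and $\sigma:\RR^d\to\RR$ with $\sigma(0)=0$. We think of $\sigma(x)$ as the arrival time of the front $U$ at $x$. Moving the origin of space-time to $(\sigma(y),y)$ defines an action of $\RR^d$,
\[
\Theta_y(\om,U,\sigma):=\big(\sT_y\om,\ U(\sigma(y)+\cdot\,,y+\cdot),\ \sigma(y+\cdot)-\sigma(y)\big).
\]

\begin{thm}\label{T.front}
Assume (H1) and (H2), and let $e\in\cN$. There is a $\Theta$-invariant probability measure on triples $(\om,U,\sigma)$, with first marginal $\PP$, such that the following hold almost surely.

(i) $U$ solves \eqref{eq:main} on $\RR\times\RR^d$, $\sigma$ is Lipschitz, and $\sigma(x)=\frac{x\cdot e}{c^*(e)}+o(|x|)$ as $|x|\to\infty$.

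(ii) $U(\sigma(x)+s,x)\to1$ as $s\to\infty$, uniformly in $x$.

(iii) For each compact $Y\subseteq\{(t,x)\mid x\cdot e>c^*(e)t\}$ we have, as $R\to\infty$,
\[
\iint_{RY}\big(f(x,U)+|\nabla U|^2\big)=o(R^d)\qquad\text{and}\qquad\iint_{RY}(U-\theta_0)_+=o(R^{d+1}).
\]

(iv) If $b=0$, $d\le3$, and $f\in\cF$, then also $U(\sigma(x)+s,x)\to0$ as $s\to-\infty$, uniformly in $x$.
\end{thm}

{\it Remark.} In particular, such a front exists in almost every realization of the medium. We do not claim that it is uniquely determined by $\om$.

\subsection{Organization of the paper}
Section \ref{S2} contains basic estimates. In Section \ref{S3} we prove that large flames spread, and we construct $\cS$. Theorem \ref{T.front} is proved in Section \ref{S4}, Theorems \ref{T.shape} and \ref{T.hom} in Section \ref{S5}, and Theorem \ref{T.counter} in Section \ref{S6}.

\section{Preliminaries}\label{S2}

In Sections \ref{S2}--\ref{S4} we assume only (H1) and (H2). We write $\cL:=\partial_t+b\cdot\nabla-\Delta$. By parabolic regularity there is $C_1=C_1(d,M)$ such that every solution is $C_1$-Lipschitz on $[1,\infty)\times\RR^d$. The first part of the next lemma is \cite[Lemma 2.2]{LZ} with a drift added.

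\begin{lem}\label{L.speed}
Let $c':=2M+1$.

(i) If $u$ is a subsolution and $u'$ a solution, both with values in $[0,1]$, and $u(0,\cdot)\le u'(0,\cdot)$ on $B_r(y)$, then $u(t,y)\le u'(t,y)+2d\,e^{c't-r/\sqrt d}$ for $t>0$.

(ii) For each $\eta>0$ there are $r_\eta,s_\eta$ such that any solution with $u(t,\cdot)\ge\theta_1$ on $B_{r_\eta}(y)$ satisfies $u(t+s_\eta,y)\ge1-\eta$.
\end{lem}

\begin{proof}
We have $\cL(u-u')\le M|u-u'|$. The function $w:=\sum_{j,\pm}e^{\pm(x_j-y_j)+c't-r/\sqrt d}$ satisfies $\cL w\ge Mw$, and $w(0,\cdot)\ge1$ outside $B_r(y)$. Thus $u-u'\le w$, which gives (i). For (ii), apply (i) to the subsolution $g(t)$ with $g'=f_0(g)$ and $g(0)=\theta_1$, which tends to $1$.
\end{proof}

For a solution $u$ we define
\begin{equation}\label{eq:D}
D[u]:=\cL\big(2u-\tfrac12u^2\big)=(2-u)f(x,u)+|\nabla u|^2,
\end{equation}
which is comparable to $f(x,u)+|\nabla u|^2$. We integrate \eqref{eq:D} against a spatial cutoff at scale $R\ge1$ and use $\nabla\cdot b=0$. For any time interval $I$ this gives
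\begin{equation}\label{eq:energy}
\int_I\int_{B_R}D[u]\,dx\,dt\le C(d,M)\,\big(R^d+|I|R^{d-1}\big).
\end{equation}

We use the ergodic theorem in the following form \cite[Theorem 7.2]{JKO}.

\begin{thm}\label{T.erg}
Let $\{\Theta_y\}_{y\in\RR^d}$ be a measurable measure-preserving action on a probability space, let $\cI$ be its invariant $\sigma$-algebra, and let $g\in L^1$. For almost all $\xi$, the functions $x\mapsto g(\Theta_{Rx}\xi)$ converge weakly in $L^1_{\rm loc}(\RR^d)$ to the constant $\EE[g|\cI](\xi)$ as $R\to\infty$.
\end{thm}

For $\ell\in\mathbb N$, let $b_\ell(x)$ be the average of $b$ over $B_\ell(x)$, and let $a_\ell:=\EE|b_\ell(0)|$. Then $a_\ell\to0$ by (H2). Let $\Om_0$ be the full-measure set of $\om$ such that
\begin{equation}\label{eq:Om0}
\lim_{r\to\infty}\frac1{|B_r|}\int_{B_r}|b_\ell|\,dx=a_\ell\qquad\text{for each }\ell\in\mathbb N.
\end{equation}
We call $\Om'\subseteq\Om_0$ \emph{uniform} if, for each $\ell$, this convergence is uniform on $\Om'$. Each singleton in $\Om_0$ is uniform. The next lemma says that in such media the flow transports no heat on the ballistic scale. We write $\phi_R:=\phi(\cdot/R)$.

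\begin{lem}\label{L.avg}
Fix a uniform set $\Om'$, a number $\Lambda>0$, and functions $\phi\in C_c^\infty(\RR^d)$ and $\Psi\in C^2([0,1]^2)$. Let $\om\in\Om'$, let $u,U$ be solutions on a time interval $[t_1,t_2]$ of length at most $\Lambda R$, and let $v:=\Psi(u,U)$. Then
\[
\int v(t_2,\cdot)\phi_R-\int v(t_1,\cdot)\phi_R=\int_{t_1}^{t_2}\!\!\int(\cL v)\phi_R+o(R^d)\qquad\text{as }R\to\infty,
\]
uniformly in $\om,u,U,t_1,t_2$.
\end{lem}

\begin{proof}
The error equals $\iint v\,(b\cdot\nabla\phi_R+\Delta\phi_R)$, and the second term here is $O(R^{d-1})$. Let $h:=v\nabla\phi_R$, and define $h_\ell$ in the same way as $b_\ell$. At each time,
\[
\Big|\int b\cdot h\Big|=\Big|\int b_\ell\cdot h+\int b\cdot(h-h_\ell)\Big|\le\int|b_\ell||h|+M\ell\int|\nabla h|.
\]
By \eqref{eq:energy} and the Cauchy-Schwarz inequality, $\iint|\nabla h|\le CR^{d-1/2}$. By \eqref{eq:Om0}, $\iint|b_\ell||h|\le C(a_\ell+o(1))R^d$. The constants do not depend on $\ell$, so we conclude by taking $R\to\infty$ and then $\ell\to\infty$.
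\end{proof}

Finally, a ball in which $D[u]$ is small is either mostly burned or mostly unignited.

\begin{lem}\label{L.dich}
For each $\eta>0$ there is $\delta>0$ with the following property. If $O$ is a ball of radius $R\ge1$ and $v\in C^1(O;[0,1])$ satisfies $\int_O(f_0(v)+|\nabla v|^2)\le\delta R^{d-1}$, then
\[
|\{v<1-\eta\}|\le\eta R^d\qquad\text{or}\qquad|\{v>\theta_0+\eta\}|\le\eta R^d .
\]
\end{lem}

\begin{proof}
We may assume $2\eta<1-\theta_0$. Let $F(s):=\int_0^s\sqrt{f_0}$, so that $|\nabla F(v)|\le f_0(v)+|\nabla v|^2$. By the Poincar\'e inequality, $F(v)$ is within $C\delta R^d$ of a constant in $L^1(O)$. Since $F(\theta_0+\eta)<F(1-\eta)$, one of the sets $\{v\le\theta_0+\eta\}$ and $\{v\ge1-\eta\}$ has measure at most $C_\eta\delta R^d$. The set $\{\theta_0+\eta<v<1-\eta\}$ has measure at most $C_\eta\delta R^{d-1}$, because $f_0(v)$ is bounded below on it.
\end{proof}

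\section{Spreading in Random Flows and the Burned Region}\label{S3}

\subsection{Large flames spread}
The flow may be much faster than $c_0$, so we cannot compare with the homogeneous equation. We first show that unburned pockets of small volume burn out before the flow can resupply them.

\begin{lem}\label{L.pocket}
There are $\ve_0,\kappa\in(0,1)$ and $R_*$, depending only on $d,M,f_0$, such that if $R\ge R_*$ and a solution satisfies $\int_{B_R(y)}(1-u(0,\cdot))\le\ve_0R^d$, then $u(\kappa R,y)\ge\theta_1$.
\end{lem}

\begin{proof}
Assume $y=0$. Let $\delta:=\theta_2-\theta_1$, $w:=(\theta_2-u)_+$, and $z:=\min\{w,\delta\}^2$, so that $\delta^2w^2\le z\le w^2$. On $\{0<w<\delta\}$ the reaction is bounded below and $|\nabla z|\le w^2+|\nabla w|^2$. Hence, almost everywhere,
\[
\cL(w^2)=-2wf(x,u)-2|\nabla w|^2\le-c\big(|\nabla z|+z\chi_{\{w<\delta\}}\big).
\]
Consider the weight
\[
\phi(t,x):=\Big[1+\exp\Big(\sqrt{1+|x|^2}+(M+2)t-\tfrac R2\Big)\Big]^{-1}.
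\]
It satisfies $|\nabla\phi|\le\phi(1-\phi)$ and $\Delta\phi\le\phi(1-\phi)$, and therefore $\phi_t+b\cdot\nabla\phi+\Delta\phi\le-\phi(1-\phi)$. With $J(t):=\int w^2\phi\,dx$ and $g:=z\phi$ we obtain
\[
J'=\int\phi\,\cL(w^2)+\int w^2(\phi_t+b\cdot\nabla\phi+\Delta\phi)\le-c\int\Big(|\nabla g|+g\chi_{\{w<\delta\}}+g(1-\phi)\Big).
\]
Let $E:=\{g(t,\cdot)\ge\delta^2/2\}$. Outside $E$ we have $w<\delta$ or $\phi<\frac12$. This and the Sobolev inequality $\|g\|_{d/(d-1)}\le C\|\nabla g\|_1$ give
\[
J'\le-c\Big(|E|^{1-1/d}+\int_{\RR^d\setminus E}g\Big).
\]
Since $J\le|E|+\delta^{-2}\int_{\RR^d\setminus E}g$, it follows that $J'\le-c\min\{J,J^{1-1/d}\}$.

For large $R$ we have $J(0)\le2\ve_0R^d$. So $J\le1$ at time $C\ve_0^{1/d}R$, and $J$ decays exponentially afterwards. Let $\kappa:=\frac1{4(M+2)}$ and choose $\ve_0$ with $C\ve_0^{1/d}\le\frac\kappa2$. Then $J(\kappa R)\le e^{-cR}$. For large $R$ we also have $\phi(\kappa R,\cdot)\ge\frac12$ on $B_1$, and $w(\kappa R,\cdot)$ is $C_1$-Lipschitz. Hence $w(\kappa R,0)\le\delta$ if $R$ is large enough.
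\end{proof}

\begin{prop}\label{P.invade}
Let $\Om'$ be uniform and $\theta>\theta_0$. There are $\lambda,\rho\ge1$ such that if $\om\in\Om'$, $R\ge\rho$, and $u(0,\cdot)\ge\theta\chi_{B_R}$, then
\[
u(t,x)\ge\theta_1\qquad\text{whenever }t\ge\lambda(R+|x|).
\]
\end{prop}

\begin{proof}
We may assume $\theta\le\theta_1$. We claim that there is $\Lambda\ge1$ such that for all large $R$,
\begin{equation}\label{eq:double}
u\ge\theta_1\qquad\text{on }[2\Lambda R,8\Lambda R]\times B_{2R}.
\end{equation}
Let $\eta>0$ be small (depending on $d,\theta-\theta_0,\ve_0$), let $\delta$ be from Lemma \ref{L.dich}, and let $\Lambda:=\max\{1,2|B_5|/\delta\}$. Lemma \ref{L.avg} with $v=2u-\frac12u^2$ and $\chi_{B_4}\le\phi\le\chi_{B_5}$ shows that for large $R$,
\[
\int_0^{\Lambda R}\!\!\int_{B_{4R}}D[u]\le2|B_5|R^d.
\]
Unlike \eqref{eq:energy}, this bound does not grow with $\Lambda$. Thus Lemma \ref{L.dich} applies to $u(s,\cdot)$ on $B_{4R}$ for some $s\in(0,\Lambda R)$.

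Now fix $\phi\ge0$ supported in $B_1$ with $\int\phi=1$. Since $\cL u\ge0$, Lemma \ref{L.avg} gives $\int u(s,\cdot)\phi_R\ge(\theta-o(1))R^d$. The second alternative in Lemma \ref{L.dich} would bound this integral by $(\theta_0+C\eta)R^d$, which is impossible for small $\eta$. So the first alternative holds, and
\[
\int_{B_{4R}}(1-u(s,\cdot))\le C\eta R^d\le\tfrac12\ve_0R^d .
\]
Lemma \ref{L.avg} with $v=1-u$ and $\chi_{B_3}\le\phi\le\chi_{B_4}$ now gives $\int_{B_{3R}}(1-u(t,\cdot))\le\ve_0R^d$ for all $t\in[\Lambda R,8\Lambda R]$ and large $R$. Then \eqref{eq:double} follows from Lemma \ref{L.pocket}.

Let $R_k:=2^kR$ and $t_k:=2\Lambda(R_k-R)$. We apply \eqref{eq:double} inductively, starting at time $t_k$ with radius $R_k$, and find that $u\ge\theta_1$ on $[t_{k+1},t_{k+2}]\times B_{R_{k+1}}$ for all $k\ge0$. Since $t_{k+2}\le4\Lambda R_{k+1}$, the proposition holds with $\lambda:=4\Lambda$.
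\end{proof}

\subsection{Arrival times}
By Egorov's theorem and inner regularity, there is a compact uniform set $\Om_1$ with $\PP[\Om_1]>0$. If $b=0$ almost surely, we take $\Om_1:=\{b=0\}$. For the rest of Sections \ref{S3} and \ref{S4}, let $\lambda,\rho$ be given by Proposition \ref{P.invade} for $\Om_1$ and $\theta_1$. We call $y\in\RR^d$ \emph{good} if $\sT_y\om\in\Om_1$. For a solution $u$ let
\[
\tau_u(x):=\inf\big\{t\ge0\mid u(t',x')\ge\theta_1\text{ whenever }t'>t+\lambda|x'-x|\big\}.
\]
This function is either identically $\infty$ or $\lambda$-Lipschitz. By Lemma \ref{L.speed}(ii), with $C_\eta:=\lambda r_\eta+s_\eta$,
\begin{equation}\label{eq:T1}
u(t,x)\ge1-\eta\qquad\text{for }t>\tau_u(x)+C_\eta .
\end{equation}
If $y$ is good, then Proposition \ref{P.invade} shows that
\begin{equation}\label{eq:T2}
u(t,\cdot)\ge\theta_1\text{ on }B_\rho(y)\quad\Longrightarrow\quad\tau_u(y)\le t+\lambda\rho .
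\end{equation}
For good $y$, let $u_y$ be the solution with initial datum $\theta_1\chi_{B_\rho(y)}$, and let $\tau_y:=\tau_{u_y}$. Any solution satisfies $u(t,\cdot)\ge u_y(0,\cdot)$ for $t>\tau_u(y)+\lambda\rho$. The comparison principle therefore gives
\begin{equation}\label{eq:T3}
\tau_u(x)\le\tau_u(y)+\lambda\rho+\tau_y(x).
\end{equation}

We have no moment bounds on the distance to the nearest good point. We avoid the need for them by defining the travel time between arbitrary points to be
\[
m(y,x,\om):=\sup_{z\text{ good}}\,[\tau_z(x)-\tau_z(y)],
\]
with $m:=0$ on the null set where there are no good points. Then $m$ satisfies the triangle inequality, $|m(y,x,\om)|\le\lambda|x-y|$, and $m(y,x,\sT_z\om)=m(y+z,x+z,\om)$. It is measurable by the projection theorem, because $\tau_z(x)$ is lower semicontinuous in $(z,\om)$. From \eqref{eq:T2} and \eqref{eq:T3} we get
\begin{equation}\label{eq:T4}
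|m(y,x,\om)-\tau_y(x)|\le\lambda\rho\qquad\text{if $y$ is good.}
\end{equation}

\begin{lem}\label{L.mu}
There is a convex, positively homogeneous function $\mu$ with $\frac{|x|}{c'\sqrt d}\le\mu(x)\le\lambda|x|$ such that almost surely
\begin{equation}\label{eq:mu}
m(0,x,\om)=\mu(x)+o(|x|)\qquad\text{as }|x|\to\infty.
\end{equation}
\end{lem}

\begin{proof}
For each $x$, the subadditive ergodic theorem \cite{Kin} shows that $\frac1nm(0,nx,\om)$ converges almost surely. Since $m$ is $\lambda$-Lipschitz in each spatial argument, the limit is invariant under all $\sT_z$. So it equals the constant $\mu(x):=\lim_{r\to\infty}\frac1r\EE\,m(0,rx,\cdot)$. This function is positively homogeneous, subadditive, and $\lambda$-Lipschitz. We obtain \eqref{eq:mu} from a countable dense set of directions and the Lipschitz bound. For $\om\in\Om_1$, Lemma \ref{L.speed}(i) with $u'=0$ gives $\tau_0(x)\ge|x|/(c'\sqrt d)-C$. Together with \eqref{eq:T4} this proves the lower bound on $\mu$.
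\end{proof}

We now define
\[
\cS:=\{x\in\RR^d\mid\mu(x)<1\}.
\]
This is a bounded open convex neighborhood of $0$. It has a unique supporting hyperplane at $x_*\in\partial\cS$ precisely when $\mu$ is differentiable at $x_*$. In that case $\nabla\mu(x_*)=e/c^*(e)$, where $e$ is the outer normal.

\begin{prop}\label{P.lower}
The following hold for almost all $\om$.

(i) If $u$ invades, then $u(t,tx)\to1$ as $t\to\infty$, uniformly on compact subsets of $\cS$.

(ii) If $A$ is open, $\theta>\theta_0$, and $u^\ve(0,\cdot)\ge\theta\chi_A$, then $u^\ve(t,\cdot)\to1$ locally uniformly on $A+t\cS$ for each $t>0$.
\end{prop}

\begin{proof}
By Egorov's theorem, \eqref{eq:mu} holds uniformly on some $\Om_2\subseteq\Om_1$ of positive probability. By Theorem \ref{T.erg}, almost surely each $y\in\RR^d$ is the limit of points $\ve z_\ve$ with $\sT_{z_\ve}\om\in\Om_2$.

(i) Fix $z$ with $\sT_z\om\in\Om_2$. Then $\tau_u(z)<\infty$ by \eqref{eq:T2}, so $\tau_u(x)\le\mu(x)+o(|x|)$ by \eqref{eq:T3} and \eqref{eq:T4}. Now use \eqref{eq:T1}.

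(ii) Let $y\in A$, let $z_\ve$ be as above, and let $u$ be the unscaled solution. For small $\ve$, Proposition \ref{P.invade} (for $\Om_1$ and $\theta$) and \eqref{eq:T2} bound $\tau_u(z_\ve)$ independently of $\ve$. So \eqref{eq:T3} and \eqref{eq:T4} give $\ve\tau_u(x/\ve)\le\mu(x-y)+o(1)$, locally uniformly in $x$. By \eqref{eq:T1}, $u^\ve(t,\cdot)\to1$ locally uniformly on $y+t\cS$.
\end{proof}

\section{From Spreading Speeds to Random Fronts}\label{S4}

In this section we prove Theorem \ref{T.front}. We will obtain the front by observing one spreading solution from a random distant point, at the moment when it arrives there.

\begin{proof}[Proof of Theorem \ref{T.front}]
Let $x_*\in\partial\cS$ be a point of differentiability of $\mu$ with $p:=\nabla\mu(x_*)=e/c^*(e)$.

\emph{Step 1. Construction.}
Let $X$ be the set of triples $\xi=(\om,U,\sigma)$ such that $\om\in\Om$, the function $U:\RR\times\RR^d\to[0,1]$ is $C_1$-Lipschitz, and $\sigma$ is $\lambda$-Lipschitz with $\sigma(0)=0$. Under locally uniform convergence $X$ is compact and metrizable, and $\Theta$ acts on it continuously.

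Fix $\om_0\in\Om_1$ that satisfies \eqref{eq:mu}, as well as the conclusion of Theorem \ref{T.erg} for the following countable family of functions on $\Om$: a dense subset of $C(\Om)$, the function $\chi_{\Om_1}$, and the functions $(m(0,x,\cdot)-\mu(x))_+$ with $x\in\mathbb Z^d$. In the medium $\om_0$, let $u:=u_0$ be the solution started from $\theta_1\chi_{B_\rho}$, and let $\tau:=\tau_0$. Then $\tau(y)=\mu(y)+o(|y|)$ by \eqref{eq:T4}. Define
\[
\xi_y:=\big(\sT_y\om_0,\ u(\max\{\tau(y)+\cdot\,,1\},y+\cdot),\ \tau(y+\cdot)-\tau(y)\big)\in X,
\]
so that $\Theta_z\xi_y=\xi_{y+z}$. For $\delta<\frac12|x_*|$, let $\QQ_{\delta,N}$ be the law of $\xi_y$ when $y$ is uniformly distributed in $NB_\delta(x_*)$. Let $\QQ_\delta$ be a weak limit point of $\QQ_{\delta,N}$ as $N\to\infty$, and let $\QQ$ be a weak limit point of $\QQ_\delta$ as $\delta\to0$. The measures $\QQ_\delta$ and $\QQ$ are $\Theta$-invariant, and their first marginal is $\PP$ by the choice of $\om_0$.

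Note that $\tau\to\infty$ uniformly on $NB_\delta(x_*)$. For each $n$, the set of triples for which $U$ solves \eqref{eq:main} in the sense of distributions on $(-n,\infty)\times\RR^d$ is closed, and it has full $\QQ_{\delta,N}$-measure for large $N$. So $U$ is an entire solution $\QQ$-almost surely. In the same way, $\QQ$-almost surely $U(t,x)\ge\theta_1$ for all $t\ge\sigma(x)$. This and Lemma \ref{L.speed}(ii) prove (ii).

We also need to know that $U$ does not burn long before time $\sigma$. Consider the closed set
\[
Z:=\Big\{\xi\in X\ \Big|\ \min_{\overline{B_\rho}}U(t,\cdot)\le\theta_1\text{ for all }t\le-\lambda\rho-1\Big\}.
\]
If $y$ is good and $\tau(y)>\lambda\rho+1$, then $\xi_y\in Z$ by \eqref{eq:T2}. Hence
\begin{equation}\label{eq:Z}
\QQ[Z]\ge\PP[\Om_1]>0 .
\end{equation}

\emph{Step 2. The slope of $\sigma$.}
Since $\frac1N\tau(N\,\cdot)\to\mu$ locally uniformly, $\nabla\tau(N\,\cdot)\to\nabla\mu$ weakly-$*$ in $L^\infty$. Therefore $\EE_{\QQ_\delta}\sigma(x_*)$ is the average of $\nabla\mu(y)\cdot x_*$ over $y\in B_\delta(x_*)$. For almost all such $y$,
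\[
\nabla\mu(y)\cdot x_*=\mu(y)+\nabla\mu(y)\cdot(x_*-y)=1+O(\delta).
\]
So $\EE_\QQ\sigma(x_*)=1$, and invariance gives
\begin{equation}\label{eq:mean}
\EE_\QQ\,\sigma(nx_*)=n\qquad\text{for }n\in\mathbb N.
\end{equation}
Next, $\tau(y+x)-\tau(y)\le m(0,x,\sT_y\om_0)$ by the definition of $m$. Hence for $x\in\mathbb Z^d$,
\begin{equation}\label{eq:plus}
\EE_\QQ(\sigma(x)-\mu(x))_+\le\EE(m(0,x,\cdot)-\mu(x))_+=o(|x|).
\end{equation}

Apply Theorem \ref{T.erg} to $g_i(\xi):=\sigma(e_i)$, for which $g_i(\Theta_y\xi)=\sigma(y+e_i)-\sigma(y)$. It shows that, almost surely, every locally uniform limit point of $\frac1R\sigma(R\,\cdot)$ has the constant gradient $q$ with $q_i:=\EE_\QQ[g_i|\cI]$. That is, $\sigma(x)=q\cdot x+o(|x|)$. By \eqref{eq:plus} and homogeneity, almost surely $q\cdot x\le\mu(x)$ for all $x$. In particular $q\cdot x_*\le1$, while $\EE_\QQ[q\cdot x_*]=1$ by \eqref{eq:mean}. So almost surely $q\cdot x_*=\mu(x_*)$, and $q$ is a subgradient of $\mu$ at $x_*$. Thus $q=p$, which proves (i).

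By \eqref{eq:Z}, the invariant event $\{\EE_\QQ[\chi_Z|\cI]>0\}$ has positive probability. We replace $\QQ$ by its conditioning on this event. The new measure is invariant and satisfies (i) and (ii). Its first marginal is invariant and absolutely continuous with respect to the ergodic measure $\PP$, so it equals $\PP$. Moreover, now almost surely
\begin{equation}\label{eq:dens}
\lim_{R\to\infty}R^{-d}\,|\{x\in RO\mid\Theta_x\xi\in Z\}|>0\qquad\text{for every ball }O.
\end{equation}

\emph{Step 3. The heat budget.}
Since $|\sigma|\le\lambda R$ on $B_R$, \eqref{eq:energy} gives for $R\ge1$
\[
\frac1{|B_R|}\int_{B_R}\int_{\sigma(x)-R}^{\sigma(x)+R}D[U](t,x)\,dt\,dx\le C .
\]
By invariance, the expectation of the inner integral does not depend on $x$. Taking $R\to\infty$ yields
\begin{equation}\label{eq:budget}
\EE_\QQ\int_{-\infty}^\infty D[U](t,0)\,dt\le C .
\end{equation}
Let $H_n(\xi):=\int_{|t|>n}D[U](t,0)\,dt$. By \eqref{eq:budget}, $\EE_\QQ[H_n|\cI]\to0$ almost surely as $n\to\infty$. Let $Y\subseteq\{t<p\cdot x\}$ be compact, and let $O$ be a ball with $Y\subseteq\RR\times O$. By (i), for each $n$ and all large $R$ we have $|t-\sigma(x)|>n$ on $RY$. Theorem \ref{T.erg} then gives
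\[
\limsup_{R\to\infty}R^{-d}\iint_{RY}D[U]\le\lim_{R\to\infty}R^{-d}\int_{RO}H_n(\Theta_x\xi)\,dx=|O|\,\EE_\QQ[H_n|\cI].
\]
Taking $n\to\infty$ proves the first claim in (iii).

For the second claim we may assume that $Y=I\times\overline O$, with $I$ an interval and $O$ a ball. Let $O'$ be the concentric ball of half the radius. Let $R$ be large, let $t\in I$, and let $x\in RO'$ satisfy $\Theta_x\xi\in Z$. Then $Rt-\sigma(x)\le-\lambda\rho-1$, so $U(Rt,\cdot)\le\theta_1$ somewhere in $\overline{B_\rho(x)}$. By the Lipschitz bound, $U(Rt,\cdot)\le\theta_2$ on a ball of fixed radius inside $B_{\rho+1}(x)$. Integrating over such $x$ and using \eqref{eq:dens}, we find $c>0$ such that for all large $R$,
\[
|\{x\in RO\mid U(Rt,x)\le\theta_2\}|\ge cR^d\qquad\text{for all }t\in I.
\]
For any small $\eta>0$, this excludes the first alternative of Lemma \ref{L.dich} for $U(Rt,\cdot)$ on $RO$. By the first claim in (iii), the hypothesis of that lemma holds for all $t\in I$ outside a set of measure $o(1)$. For these $t$ the second alternative holds, so $\iint_{RY}(U-\theta_0)_+\le(C\eta+o(1))R^{d+1}$. This proves (iii).

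\emph{Step 4. Proof of (iv).}
In this case all points are good, and we may take $\rho$ so large that \eqref{eq:BW} holds for $u$. Let $\eta<\min\{1/\rho,1-\theta_1\}$. If $t$ is large and $u(t,x)\ge\eta$, then by \eqref{eq:BW} there is $y$ within a bounded distance of $x$ with $u(t,\cdot)\ge\theta_1$ on $B_\rho(y)$. By \eqref{eq:T2}, $\tau(x)<t+C'_\eta$ for a constant $C'_\eta$. Passing to the limit as in Step 1, we find that almost surely $U(t,x)\le\eta$ whenever $t\le\sigma(x)-C'_\eta$.
\end{proof}

\section{From Fronts to the Wulff Shape and Homogenization}\label{S5}

We now also assume (H3), which is used only in the next lemma. Fix a smooth non-increasing $\psi:[0,1]\to[0,1]$ with $\psi=1$ on $[0,\frac{\theta_0+\theta_1}2]$ and $\psi=0$ on $[\theta_1,1]$.

\begin{lem}\label{L.compare}
There is $C$ such that for almost all $\om$, any two solutions $u\le U$ satisfy
\[
\cL\big[u^2\psi(U)^2\big]\le C\,D[U].
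\]
\end{lem}

\begin{proof}
With $k:=\psi^2$, the left-hand side equals
\[
2uk(U)f(x,u)+u^2k'(U)f(x,U)-2k(U)|\nabla u|^2-4uk'(U)\nabla u\cdot\nabla U-u^2k''(U)|\nabla U|^2 .
\]
The first term vanishes unless $u\le U\le\theta_1$, so it is at most $2Kf(x,U)$ by (H3). The second term is non-positive, and the last is at most $C|\nabla U|^2$. Since $k'=2\psi\psi'$, the fourth term is at most $2k(U)|\nabla u|^2+8\psi'(U)^2|\nabla U|^2$. The first part of this bound is cancelled by the third term.
\end{proof}

\begin{prop}\label{P.upper}
The following holds for almost all $\om$. Let $e\in\cN$, $p:=e/c^*(e)$, $a\in\RR$, and $\alpha>0$. If $u^\ve(0,\cdot)\le(1-\alpha)\chi_{\{p\cdot x\le a\}}$ for all small $\ve$, then for each $t>0$,
\[
u^\ve(t,\cdot)\to0\qquad\text{in }L^1_{\rm loc}(\{p\cdot x>a+t\}).
\]
\end{prop}

\begin{proof}
Let $\cN'$ be a countable dense subset of $\cN$. For $e'\in\cN'$, the conclusions of Theorem \ref{T.front} hold on a $\sigma$-compact set of triples of full measure, whose projection to $\Om$ has full $\PP$-measure. So almost every $\om$ belongs to $\Om_0$, satisfies the inequality in (H3), and admits a pair $(U,\sigma)$ with properties (i)--(iii) of that theorem for each $e'\in\cN'$. Fix such $\om$.

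Let $O$ be a ball and $\delta>0$ a number such that $p\cdot x>a+t+5\delta$ on $\overline O$. Choose $\Lambda$ with $O\subseteq B_\Lambda$ and $\dist(O,\partial B_\Lambda)>\sqrt d\,c't$. By Lemma \ref{L.speed}(i), setting $u^\ve(0,\cdot)$ equal to $0$ outside $B_\Lambda$ changes $u^\ve(t,\cdot)$ on $O$ by $o(1)$. We assume this has been done. Pick $e'\in\cN'$ such that $p':=e'/c^*(e')$ satisfies $\Lambda|p-p'|\le\delta$, and let $(U,\sigma)$ be the corresponding pair. Then $p'\cdot x\le a+\delta$ on the support of $u^\ve(0,\cdot)$, and $p'\cdot x>a+t+4\delta$ on $\overline O$.

Let $R:=1/\ve$, let $u$ be the unscaled solution, and let $V(s,x):=U(s+R(a+2\delta),x)$. On the support of $u(0,\cdot)$ we have $\sigma\le R(a+\delta)+o(R)$, so $V(0,\cdot)\ge1-\alpha$ there for large $R$. Hence $u\le V$. Theorem \ref{T.front}(iii) with $Y=[a+2\delta,a+t+3\delta]\times\overline O$ provides $t_R\in[Rt,R(t+\delta)]$ such that
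\begin{equation}\label{eq:small}
\int_0^{t_R}\!\!\int_{RO}D[V]=o(R^d)\qquad\text{and}\qquad\int_{RO}(V(t_R,\cdot)-\theta_0)_+=o(R^d).
\end{equation}

Let $0\le\phi\in C_c^\infty(O)$. Since $u(0,\cdot)=0$ on $RO$, Lemmas \ref{L.avg} and \ref{L.compare} and the first estimate in \eqref{eq:small} give
\[
\int u(t_R,\cdot)^2\,\psi(V(t_R,\cdot))^2\,\phi_R=o(R^d).
\]
By the second estimate, $\psi(V(t_R,\cdot))=1$ on $RO$ outside a set of measure $o(R^d)$. With the Cauchy-Schwarz inequality we obtain $\int u(t_R,\cdot)\phi_R=o(R^d)$. Finally, $\cL u\ge0$ and Lemma \ref{L.avg} give
\[
\int u(Rt,\cdot)\phi_R\le\int u(t_R,\cdot)\phi_R+o(R^d)=o(R^d).
\]
This says that $\int u^\ve(t,\cdot)\phi\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.shape}]
Part (i) follows from Proposition \ref{P.invade} with $\Om'=\{\om\}\subseteq\Om_0$ and Lemma \ref{L.speed}(ii). The last claim in (ii) is Proposition \ref{P.lower}(i).

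Let $\mu(x)>1$. If $y$ is a point of differentiability of $\mu$ close enough to $x$, then $p:=\nabla\mu(y)$ satisfies $p\cdot x=\mu(y)+p\cdot(x-y)>1$. By homogeneity, $p=e/c^*(e)$ for some $e\in\cN$. The rescalings $u^\ve$ of $u$ satisfy the hypothesis of Proposition \ref{P.upper} for every $a>0$. Hence $u(t,t\,\cdot)=u^{1/t}(1,\cdot)\to0$ in $L^1$ on a neighborhood of $x$. Moreover, Lemma \ref{L.speed}(i) shows that $u(t,t\,\cdot)\to0$ in $L^1(\RR^d\setminus B_{2c'\sqrt d})$. Since $|\partial\cS|=0$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.hom}]
By Proposition \ref{P.lower}(ii), $u^\ve(t,\cdot)\to1$ on $A+t\cS$. By Proposition \ref{P.upper}, $u^\ve(t,\cdot)\to0$ in $L^1_{\rm loc}$ on the complement of
\[
\bigcap_{e\in\cN}\Big\{x\ \Big|\ x\cdot e\le\sup_{y\in A}y\cdot e+c^*(e)t\Big\}.
\]
In both cases this intersection is the closure of the convex set $A+t\cS$, whose boundary has measure zero. Finally, Theorem \ref{T.shape} determines $\cS$ uniquely from $\PP$, so $\cS$ is invariant under rotations if $\PP$ is.
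\end{proof}

\section{Failure of Uniform Convergence and of Homogenization for $d\ge4$}\label{S6}

In this section we prove Theorem \ref{T.counter}. Our medium contains long thin \emph{fuses}, which burn quickly but produce too little heat to ignite their surroundings. They come in collinear pairs separated by a short gap. In each gap we place a ball whose ignition temperature lies between the temperature generated there by one fuse and that generated by both.

\subsection{The medium}
Let $d\ge4$, $\gamma(u):=\min\{1,4(1-u)\}$, and $f_0(u):=\gamma(u)(u-\frac12)_+$. Thus $\theta_0=\frac12$ and $\theta_1=\frac34$. We apply Proposition \ref{P.invade} to the deterministic medium $(0,f_0)$ and use the comparison principle. This gives $\lambda',\rho'$ such that for $b=0$, any $f\ge f_0$, and any solution,
\begin{equation}\label{eq:AW}
u(t_0,\cdot)\ge\tfrac23\text{ on }B_{\rho'}(y)\quad\Longrightarrow\quad u(t,x)\ge\tfrac34\text{ for }t\ge t_0+\lambda'(\rho'+|x-y|).
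\end{equation}
Let $G_s$ be the heat kernel, and let $\Gamma(x):=\int_0^\infty G_s(x)\,ds=c_d|x|^{2-d}$. We now fix several constants, all depending only on $d$.

Choose $n_0\ge1$ with $(1+\frac1{n_0})^{d-1}\le1.1$. For a segment or half-line $J$, let $J^-$ and $J^+$ be its open neighborhoods of radii $1$ and $1+\frac1{n_0}$. Covering $J^+$ by balls of radius $3$ with unit spacing along $J$, we see that $\Gamma*\chi_{J^+}\le C(1+\dist(\cdot,J))^{3-d}$. Here we use $d\ge4$. Choose $q\in(0,1]$ so that
\begin{equation}\label{eq:PJ}
P_J:=q\,\Gamma*\chi_{J^+}\le\tfrac1{16}(1+\dist(\cdot,J))^{3-d}.
\end{equation}
Choose $r>\rho'$ so large that the principal Dirichlet eigenvalue of $-\Delta$ on $B_r$ is at most $\frac12$, and the eigenfunction $\varphi$ with $\varphi(0)=\max\varphi=1$ is at least $\frac89$ on $B_{\rho'}$. Let
\begin{equation}\label{eq:beta}
W:=32(r+3),\qquad s_1:=\frac1{20W},\qquad\beta:=\frac q2\min_{|x|\le2}\int_0^{s_1}(G_s*\chi_{B_1})(x)\,ds\in\big(0,\tfrac1{16}\big).
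\end{equation}

For $\ell>0$ let $a:=qc_dv_{d-1}\ell^{3-d}/(d-3)$, where $v_{d-1}$ is the volume of the unit ball in $\RR^{d-1}$. Consider a half-line $J=[\ell,\infty)\nu$ with $\nu\in\Sph$. As $\ell\to\infty$, we have $a^{-1}q\Gamma*\chi_{J^-}\to1$ and $a^{-1}P_J\to(1+\frac1{n_0})^{d-1}$, uniformly on $B_{r+1}$. We may therefore fix $\ell\ge r+4$ with
\begin{equation}\label{eq:ell}
a\le\frac\beta2\qquad\text{and}\qquad(2\ell-1)^{3-d}\le\beta,
\end{equation}
and then (by Dini's theorem) a time $s_2$, such that for $J=[\ell,L]\nu$ with any sufficiently large $L$,
\begin{equation}\label{eq:gate}
P_J\le1.2a\ \text{ on }B_{r+1}\qquad\text{and}\qquad q\int_0^{s_2}G_s*\chi_{J^-}\,ds\ge0.9a\ \text{ on }\overline{B_r}.
\end{equation}

Let $L_k:=2^k$ and $\delta_k:=2^{k/2}$ for $k\ge k_0$, where $k_0=k_0(d)$ is sufficiently large. A \emph{rod} of level $k$, with center $z$ and direction $\nu$, is the segment $z+[-L_k,L_k]\nu$. Its two \emph{fuses} are the segments $z\pm[\ell,L_k]\nu$. For each $k\ge k_0$, independently, we sample rods of level $k$ from a Poisson process on $\RR^d\times\Sph$ with intensity $kL_k^{-d}\,dz\,d\nu$. We discard a sampled rod of level $k$ if another sampled rod of level at least $k$ lies within distance $\delta_k$ of it. The remaining rods have the following separation property:
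\begin{equation}\label{eq:sep}
\text{distinct rods of levels $j$ and $k$ are at distance at least }\delta_{\min\{j,k\}}.
\end{equation}

\begin{lem}\label{L.rods}
Almost surely, for every $e\in\Sph$ there are remaining rods of all sufficiently large levels $k$ whose centers and directions satisfy $z_k/L_k\to0$ and $\nu_k\to e$.
\end{lem}

\begin{proof}
Fix a rod of level $k$ and let $j\ge k$. A rod of level $j$ with a given direction comes within $\delta_k$ of it only if its center lies in the $\delta_k$-neighborhood of a parallelogram with sides $2L_j$ and $2L_k$. This set has volume at most $CL_jL_k\delta_k^{d-2}$. So the expected number of sampled rods of levels $j\ge k$ that come this close is at most
\[
C\sum_{j\ge k}jL_j^{1-d}L_k\delta_k^{d-2}\le Ck(\delta_k/L_k)^{d-2}\le Ck2^{-k}.
\]
By the Mecke formula \cite[Theorem 4.1]{LP}, the expected number of discarded rods of level $k$ centered in $B_{L_k}$ is at most $Ck^22^{-k}$. On the other hand, for a non-empty open $O\subseteq B_1\times\Sph$, the probability that no sampled rod of level $k$ has $(z/L_k,\nu)\in O$ is $e^{-c_Ok}$ with $c_O>0$. Both bounds are summable. The claim follows from the Borel-Cantelli lemma, applied to a countable base of sets $O$.
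\end{proof}

From now on we consider only the remaining rods. Let $\mathcal Z$ be the set of their centers and $\mathcal J$ the union of their fuses. We define
\begin{equation}\label{eq:f}
f(x,u):=\gamma(u)\Big[(u-\vartheta_1(x))_++q\min\big\{1,\beta^{-1}(u-\vartheta_2(x))_+\big\}\Big],
\end{equation}
where
\begin{align*}
\vartheta_1(x)&:=\min\big\{\tfrac12,\ 1.5a+(\dist(x,\mathcal Z)-r)_+\big\},\\
\vartheta_2(x)&:=\min\big\{1,\ \beta+n_0(\dist(x,\mathcal J)-1)_+\big\}.
\end{align*}
The second term in the bracket vanishes for $u\le\beta$, and also outside the tubes $J^+$ around the fuses. It equals $q$ in the tubes $J^-$ when $u\ge2\beta$.

This $f$ satisfies (H1) with a deterministic $M$. It is a function of the Poisson process that commutes with isometries of $\RR^d$, so it is stationary, isotropic, and mixing. It is non-decreasing in $u\in[0,\frac34]$, so (H3) holds with $K=1$. It vanishes for $u\le a$. It is non-increasing on a fixed neighborhood of $u=1$, because there the bracket is uniformly Lipschitz and at least $\frac14$. So $f$ is an ignition reaction. Finally, monotonicity and the vanishing for $u\le a$ show that $f\in\cF$, with any $\zeta\in(0,c_0^2/4)$ and $\zeta'=a\zeta$.

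\subsection{The burned region moves slowly}
A half-space that meets both fuses of a rod also contains its center. This is why the gaps cannot accelerate a planar front by much.

\begin{lem}\label{L.slow}
Let $h_0:=(r+3)\log\frac{10}a$. If $e\in\Sph$ and $u(0,\cdot)$ is supported in $\{x\cdot e\le n\}$, then
\[
u(t,x)\le\tfrac14\qquad\text{whenever }x\cdot e\ge n+h_0+Wt .
\]
\end{lem}

\begin{proof}
Let $h(t,x):=x\cdot e-n-h_0-Wt$ and $\Phi:=\frac a{10}e^{-h/(r+3)}$. Then $\Phi_t-\Delta\Phi\ge31\Phi$, and $\Phi\ge1$ where $h\le-h_0$. We say that a fuse $J$ is \emph{on} at time $t$ if $J^+$ meets $\{h(t,\cdot)\le0\}$. Let $V$ solve
\[
V_t-\Delta V=q\sum_{J\text{ on at time }t}\chi_{J^+},\qquad V(0,\cdot)=0.
\]
The tubes are disjoint, so the source is bounded. By Duhamel's formula, $V$ is a sum of contributions of the fuses, and that of $J$ is at most $P_J$.

\emph{Claim.} If $h(t,x)\ge-h_0$, then all rods other than one nearest to $x$ contribute at most $\frac a{10}$ to $V(t,x)$ in total.

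Call a rod of level $k$ \emph{close} if its distance from $x$ is less than $\delta_k/2$. By \eqref{eq:sep}, close rods have distinct levels $k_1<k_2<\dots$, and for $i\ge2$ the $i$-th one is at distance at least $\delta_{k_{i-1}}/2$ from $x$. Also, every rod except the nearest one is at distance at least $\delta_{k_0}/2$. So by \eqref{eq:PJ}, the close rods other than the nearest one contribute at most $C\sum_{k\ge k_0}\delta_k^{3-d}$.

Let $E_k$ be the union of the tubes $J^+$ of all rods of level $k$ that are not close. It does not meet $B_{\delta_k/4}(x)$, and by \eqref{eq:sep} it meets any ball of radius $\delta_k/4$ in a set of measure at most $C\delta_k$. Hence $|E_k\cap B_R(x)|\le C\delta_k^{1-d}|B_R|$ for all $R>0$. It follows that
\begin{equation}\label{eq:layer}
\int_{E_k}G_s(x-y)\,dy\le C\delta_k^{1-d}\qquad\text{for all }s>0,
\end{equation}
since $G_s$ is radially decreasing. Suppose that $y\in E_k$ lies in the tube of a fuse that is on at time $t-s$. Then $2L_k\ge h(t-s,y)\ge-h_0-|x-y|+Ws$, so $s\le3L_k+|x-y|$ if $k_0$ is large. If $s\ge6L_k$, this gives $|x-y|\ge s/2$, and then $G_s(x-y)\le Ce^{-s/32}G_{2s}(x-y)$. By \eqref{eq:layer}, the contribution of $E_k$ is therefore at most
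\[
C\delta_k^{1-d}\Big(6L_k+\int_0^\infty e^{-s/32}\,ds\Big)\le C\delta_k^{3-d}.
\]
Since $d\ge4$, the sum $\sum_{k\ge k_0}\delta_k^{3-d}$ tends to $0$ as $k_0\to\infty$. This proves the claim.

Extend $f$ by $0$ for $u>1$. We now show that $\bar u:=\Phi+V$ is a supersolution. We only need to consider points where $\bar u<1$. There $h>-h_0$, so the claim applies. We bound the two terms in the bracket in \eqref{eq:f} separately.

The second term is at most $V_t-\Delta V$. This is clear unless $x\in J^+$ for a fuse $J$ that is not on. In that case $h(t,x)>0$, and the other fuse of the same rod is at distance at least $2\ell-2$ from $x$. By \eqref{eq:PJ} and \eqref{eq:ell}, $\bar u\le\frac a{10}+\frac a{10}+\frac\beta{16}\le\beta$, so the term vanishes.

The first term is at most $31\Phi$. If $\dist(x,\mathcal Z)\ge r+1$, then $V\le\frac18+\frac a{10}\le\frac12=\vartheta_1(x)$, so the term is at most $\Phi$. Now let $x\in B_{r+1}(z)$, with $z$ the center of a rod. If at most one of its fuses is on, then \eqref{eq:gate} gives $V\le1.3a\le\vartheta_1(x)$, and the term is again at most $\Phi$. If both are on, then each contains a point with $h\le2$. Since $z$ lies between these points, $h(t,z)\le2$. So $h(t,x)\le r+3$ and $\Phi\ge\frac a{30}$. As $V\le2.5a$, the term is at most $\Phi+a\le31\Phi$.

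Since $\bar u(0,\cdot)\ge u(0,\cdot)$, the comparison principle yields $u\le\bar u$. Where $h\ge0$, we have $\bar u\le\frac a{10}+\frac18+\frac a{10}\le\frac14$.
\end{proof}

\subsection{The fuses burn quickly}
Given a solution $u$, we say that a point $y$ is \emph{lit from time $t_0$} if $u\ge2\beta$ on $[t_0,\infty)\times B_1(y)$.

\begin{lem}\label{L.fast}
(i) If a point of a fuse of level $k$ is lit from time $t_0$, then all points of this fuse are lit from time $t_0+s_1L_k$.

(ii) There is $s_3=s_3(d)$ such that if all points of both fuses of a rod with center $z$ are lit from time $t_0$, then $u(t_0+s_3,\cdot)\ge\frac23$ on $B_{\rho'}(z)$.
\end{lem}

\begin{proof}
Suppose that $E$ is contained in the two tubes $J^-$ of one rod, and $u\ge2\beta$ on $[t_0,\infty)\times E$. Then
\begin{equation}\label{eq:source}
u(t_0+s,\cdot)\ge q\int_0^sG_{s'}*\chi_E\,ds'\qquad\text{for all }s\ge0 .
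\end{equation}
Indeed, the right-hand side is at most $\frac18$ by \eqref{eq:PJ}. So $f(x,u)\ge q\chi_E$ wherever $u$ is below it, and the maximum principle applies.

(i) Let a point $y$ of the fuse be lit from time $t_0$. By \eqref{eq:beta} and \eqref{eq:source} with $E=B_1(y)$, every point within distance $1$ of $y$ is lit from time $t_0+s_1$. Repeat this $L_k$ times.

(ii) By \eqref{eq:gate} and \eqref{eq:source}, $u\ge1.8a$ on $[t_0+s_2,\infty)\times\overline{B_r(z)}$. On this cylinder consider
\[
\underline u(t,x):=1.5a+\min\big\{0.3a\,e^{(t-t_0-s_2)/2},\ \tfrac34-1.5a\big\}\,\varphi(x-z).
\]
We have $\underline u\le u$ on the parabolic boundary, and $\underline u_t-\Delta\underline u\le\underline u-1.5a\le f(x,\underline u)$. Hence $u\ge\underline u$. After a time depending only on $d$, we have $\underline u\ge\frac34\varphi(\cdot-z)$, which is at least $\frac23$ on $B_{\rho'}(z)$.
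\end{proof}

\begin{proof}[Proof of Theorem \ref{T.counter}]
Let $\eta_*:=2\beta$ and $t_*:=\frac1{2W}$. Fix a realization for which the conclusions of Lemma \ref{L.rods} and Theorem \ref{T.shape} hold.

(i) Let $u$ be any invading solution, and let $e\in\Sph$. For large $t$ choose $k$ with $L_k\in[5Wt,10Wt)$, and take the rod from Lemma \ref{L.rods}. By \eqref{eq:AW}, the point $z_k+\ell\nu_k=o(t)$ is lit from time $o(t)$. By Lemma \ref{L.fast}(i), its whole fuse is lit from time $\frac t2+o(t)$. Hence for all large $t$,
\begin{equation}\label{eq:ahead}
u(t,x_t)\ge2\beta,\qquad\text{where }x_t:=z_k+3Wt\nu_k=3Wte+o(t).
\end{equation}

If $u(0,\cdot)$ has compact support, then Lemma \ref{L.slow}, applied in all directions, shows that $u(t,\cdot)\le\frac14$ outside $B_{Wt+C}$. This and \eqref{eq:ahead} give the bound on $L_{u,\eta}(t)$. For a Wulff shape $\cS'$ in the sense of \cite{LZ}, the function $u(t,t\,\cdot)$ would converge uniformly to $1$ on $(1-\delta)\cS'$ and to $0$ outside $(1+\delta)\cS'$, for each small $\delta>0$. The first limit forces $\cS'\subseteq\overline{B_W}$, and then the second contradicts \eqref{eq:ahead}.

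Similarly, let $u(0,\cdot)=\frac34\chi_{\{x\cdot e<0\}}$. For a front speed $c$ in the sense of \cite{LZ}, the function $u(t,t\,\cdot)$ would converge locally uniformly to $1$ on $\{x\cdot e<c\}$ and to $0$ on $\{x\cdot e>c\}$. Lemma \ref{L.slow} forces $c\le W$, which again contradicts \eqref{eq:ahead}.

(ii) By Theorem \ref{T.shape} and Lemma \ref{L.slow}, $\cS\subseteq B_W$. So $A+t_*\cS$ does not meet $B_{1/2}$. Let $R:=1/\ve$ and let $u$ be the unscaled solution. Choose $k$ with $L_k\in[3R,6R)$, and take the rod from Lemma \ref{L.rods} for $e=e_1$. The points $z_k\pm2R\nu_k=\pm2Re_1+o(R)$ lie on its two fuses, and by \eqref{eq:AW} they are lit from a time independent of $R$. By Lemma \ref{L.fast}, we have $u\ge\frac23$ on $B_{\rho'}(z_k)$ at some time not exceeding $6Rs_1+C=\frac{3R}{10W}+C$. Since $z_k=o(R)$, \eqref{eq:AW} gives
\[
u^\ve(t,x)\ge\tfrac34\qquad\text{for }t\ge\frac3{10W}+\lambda'|x|+o(1).
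\]
By Lemma \ref{L.speed}(ii), $u^\ve(t_*,\cdot)\to1$ uniformly on $B_{1/(10W\lambda')}\subseteq B_{1/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} H. Berestycki and F. Hamel, \emph{Front propagation in periodic excitable media}, Comm. Pure Appl. Math. \textbf{55} (2002), 949--1032.

\bibitem{BIN} D. Burago, S. Ivanov, and A. Novikov, \emph{A survival guide for feeble fish}, Algebra i Analiz \textbf{29} (2017), 49--59.

\bibitem{CS1} P. Cardaliaguet and P. E. Souganidis, \emph{Homogenization and enhancement of the G-equation in random environments}, Comm. Pure Appl. Math. \textbf{66} (2013), 1582--1628.

\bibitem{CS2} P. Cardaliaguet and P. E. Souganidis, \emph{On the existence of correctors for the stochastic homogenization of viscous Hamilton-Jacobi equations}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 786--794.

\bibitem{CKOR} P. Constantin, A. Kiselev, A. Oberman, and L. Ryzhik, \emph{Bulk burning rate in passive-reactive diffusion}, Arch. Ration. Mech. Anal. \textbf{154} (2000), 53--91.

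\bibitem{DH} M. Damron and J. Hanson, \emph{Busemann functions and infinite geodesics in two-dimensional first-passage percolation}, Comm. Math. Phys. \textbf{325} (2014), 917--963.

\bibitem{FS} W. M. Feldman and P. E. Souganidis, \emph{Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations}, J. Math. Pures Appl. \textbf{108} (2017), 751--782.

\bibitem{Hof} C. Hoffman, \emph{Geodesics in first passage percolation}, Ann. Appl. Probab. \textbf{18} (2008), 1944--1969.

\bibitem{JKO} V. V. Jikov, S. M. Kozlov, and O. A. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, Berlin, 1994.

\bibitem{Kin} J. F. C. Kingman, \emph{The ergodic theory of subadditive stochastic processes}, J. Roy. Statist. Soc. Ser. B \textbf{30} (1968), 499--510.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, Cambridge, 2018.

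\bibitem{LZ} J. Lin and A. Zlato\v s, \emph{Stochastic homogenization for reaction-diffusion equations}, Arch. Ration. Mech. Anal. \textbf{232} (2019), 813--871; arXiv:1712.09674.

\bibitem{LS} P.-L. Lions and P. E. Souganidis, \emph{Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media}, Comm. Partial Differential Equations \textbf{30} (2005), 335--375.

\bibitem{NR} J. Nolen and L. Ryzhik, \emph{Traveling waves in a one-dimensional heterogeneous medium}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 1021--1047.

\bibitem{NX} J. Nolen and J. Xin, \emph{Asymptotic spreading of KPP reactive fronts in incompressible space-time random flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 815--839.

\bibitem{Ros} L. Rossi, \emph{The Freidlin-G\"artner formula for general reaction terms}, Adv. Math. \textbf{317} (2017), 267--298.

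\bibitem{Wei} H. F. Weinberger, \emph{On spreading speeds and traveling waves for growth and migration models in a periodic habitat}, J. Math. Biol. \textbf{45} (2002), 511--548.

\bibitem{Xin} J. Xin, \emph{Existence of planar flame fronts in convective-diffusive periodic media}, Arch. Rational Mech. Anal. \textbf{121} (1992), 205--233.

\bibitem{ZZ1} Y. P. Zhang and A. Zlato\v s, \emph{Long time dynamics for combustion in random media}, Arch. Ration. Mech. Anal. \textbf{243} (2022), 33--94.

\bibitem{ZZkpp} Y. P. Zhang and A. Zlato\v s, \emph{Homogenization for space-time-dependent KPP reaction-diffusion equations and G-equations}, arXiv:2202.08254.

\bibitem{ZZ2} Y. P. Zhang and A. Zlato\v s, \emph{Quantitative homogenization for combustion in random media}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{41} (2024), 853--876.

\bibitem{Zil} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample}, Comm. Pure Appl. Math. \textbf{70} (2017), 1798--1809.

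\bibitem{Zla1} A. Zlato\v s, \emph{Generalized traveling waves in disordered media: existence, uniqueness, and stability}, Arch. Ration. Mech. Anal. \textbf{208} (2013), 447--480.

\bibitem{Zla2} A. Zlato\v s, \emph{Propagation of reactions in inhomogeneous media}, Comm. Pure Appl. Math. \textbf{70} (2017), 884--949.

\end{thebibliography}

\end{document}
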